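\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Finite crystallization and critical thickness]{Finite crystallization and critical thickness of epitaxially strained films for elastic pair potentials}
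\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ground states of atoms that move freely in the plane and interact through a sufficiently stiff short-range pair potential are determined exactly. The potential may be smooth, and no reference lattice is prescribed. For every number $N$ of atoms, every ground state of an isolated cluster is shown to be a subset of the triangular lattice, with energy $-\lfloor 3N-\sqrt{12N-3}\rfloor$. This extends the finite crystallization theorem of Heitmann and Radin to potentials with a quadratic well. For a film of large thickness $H$ and comparable period on a rigid substrate with mismatch $\delta$, a transition is found at $|\delta|=(1+o(1))\log H/(8\pi H)$. Below this value the homogeneously strained lattice is the unique ground state, and above it every ground state contains dislocations. This is the Matthews--Blakeslee law with its sharp constant. It identifies the range in which the reference lattice of discrete thin-film models results from energy minimization.
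\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the ground states of a planar system of atoms with elastic pair interactions, both for an isolated cluster and for a film deposited on a mismatched substrate. The positions of the atoms are the only unknowns, so that vacancies, cracks, dislocations and grain boundaries all compete. Whether a strained film is free of such defects is a basic question in epitaxial growth, and the usual variational theories of thin films assume that it is.

The continuum models of \cite{Spencer,FFLM07} combine an elastic and a surface energy. Kreutz and Piovano \cite{KP} derived such a model by $\Gamma$-convergence from a discrete energy consisting of harmonic springs and of a penalty for missing bonds. In their work the atoms of film and substrate are labelled in advance by the sites of one triangular lattice of spacing $\varepsilon$, and the mismatch is at most of order $\varepsilon^{1/2}$. They point out that such a labelling seems untenable for larger mismatches, because of dislocations. The three-dimensional analysis in \cite{FKZ} also starts from a reference lattice. This leaves open whether, and for which mismatches, the atoms select that lattice.

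The question is difficult even without a substrate, where it is known as the \emph{finite crystallization problem} \cite{BL}. It was solved for the sticky disk potential by Heitmann and Radin \cite{HR}, building on Harborth \cite{Ha}, and for a piecewise affine potential by Radin \cite{Ra}; see also \cite{DF}. These potentials jump to $+\infty$ at the bottom of the well. The results for other lattices in \cite{MPS,FK} use angular three-body terms with a kink. Rigid interactions are also the basis of the work on substrates in \cite{PV,FKS} and on polycrystals in \cite{KZ}. For smooth pair potentials, Theil \cite{Th} identified the limiting energy per atom, and the ground states under periodic or clamped boundary conditions. Au Yeung, Friesecke and Schmidt \cite{AFS} proved the formation of clusters of constant density, and obtained the Wulff shape provided that the ground states are crystallized. To our knowledge, finite crystallization for all $N$ has not been established for any planar pair potential with a quadratic well.

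We consider potentials $V$ that vanish beyond the distance $1+K^{-1/2}$ and satisfy, up to that distance,
\[
V(r)\ge -1+K(r-1)^2,\qquad V(1)=-1 .
\]
The stiffness $K$ must exceed an absolute constant, which does not depend on the number of atoms. Our first result, Theorem \ref{thm:cluster}, states that for every $N$ the ground states of an isolated cluster are exactly those of the sticky disk. They are subsets of the triangular lattice, and their energy is
\[
-\lfloor 3N-\sqrt{12N-3}\rfloor .
\]
In particular, the convergence to the hexagonal Wulff shape \cite{AFS} and the $N^{3/4}$ law for the fluctuations \cite{Sch} hold for all these potentials.

Our second result, Theorem \ref{thm:film}, concerns a periodic film whose thickness $H$, measured in bond lengths, is large and comparable to its period. The film rests on a rigid substrate of spacing $1+\delta$. Set
\begin{equation}\label{eq:deltac}
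\delta_c:=\frac{\log H}{8\pi H}.
\end{equation}
For any fixed $\tau>0$, if $|\delta|\le(1-\tau)\delta_c$, the only ground state is the flat, homogeneously strained lattice. If $|\delta|\ge(1+\tau)\delta_c$ and $\delta$ is small, no ground state can be labelled by a reference lattice. Formula \eqref{eq:deltac} is the leading order of the critical thickness law of Frank and van der Merwe \cite{FvdM} and of Matthews and Blakeslee \cite{MB}, for edge dislocations in two dimensions. Classically it is obtained by comparing two prescribed states in linear elasticity. The rigorous results on misfit dislocations in \cite{FFLM18,AGZ,CS} start from continuum energies with dislocation cores. Here the law follows from minimization over all atomic positions.

In the scaling of \cite{KP} the threshold \eqref{eq:deltac} is of order $\varepsilon|\log\varepsilon|$. Below it, the reference lattice, the graph constraint and the preservation of orientation are all consequences of minimality. For mismatches of order $\varepsilon^{1/2}$, instead, dislocations remove the elastic energy at the scale of the surface energy, see Lemma \ref{lem:upper}(a). In our setting, a continuum energy with an elastic term at that scale can therefore describe only states that are constrained to be free of dislocations.

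Harborth's induction uses that adjacent bonds form angles of at least $\pi/3$. With elastic bonds this fails by a small amount at each atom, and the errors accumulate along the boundary. We rely instead on a rigidity estimate, Proposition \ref{prop:rigidity}. Up to an error controlled in $L^2$, the variation of the lattice orientation on \emph{any} set is bounded by the geometric mean of the elastic energy and of the perimeter of that set. Consequently, misoriented material can be cut off at a cost that is small compared to its own perimeter, however large the crystal is. The proof groups Whitney squares into annuli, an idea taken from the ring partitions of \cite{CDPX}. Related piecewise estimates for fields without dislocations are in \cite{FS,Fr}.

We then develop the boundary of the remaining grain into the lattice and apply the hexagonal isoperimetric inequality, with an error due to the Burgers vectors. The plan of finding a dominant grain by Euclidean isoperimetry, and then passing to a hexagonal inequality, is due to Lavoll\'ee and Swanepoel \cite{LS}, who used it for graphs whose edges have length exactly one. For films we also need the sharp self-energy of dislocations that are not well separated. Continuum estimates of this kind are in \cite{DGP,Gi}; we give a short direct argument.

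We do not compute the required stiffness. Potentials with long-range tails, deformable substrates and three-dimensional systems are not covered.

Section \ref{sec:setting} presents the model and the bond graph. Section \ref{sec:rigidity} contains the rigidity estimates. Isolated clusters are treated in Section \ref{sec:cluster}, and films in Section \ref{sec:film}.

\section{The mathematical setting}\label{sec:setting}

Let $\omega_1=(1,0)$, $\omega_2=\frac12(1,\sqrt3)$, $\omega_3=\omega_2-\omega_1$, and let $\cL=\Z\omega_1+\Z\omega_2$ be the triangular lattice. Its $j$-th row consists of the points at height $\frac{\sqrt3}{2}j$. Unless otherwise stated, $c$ and $C$ are positive absolute constants. We use a small absolute constant $\eta>0$, and write $C_\eta$ for constants that depend on it. The stiffness $K$ is taken large after $\eta$ has been chosen.

\subsection{The discrete model}\

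\textbf{Potentials.} We consider lower semicontinuous functions $V:[0,\infty)\to\R\cup\{+\infty\}$ such that
\begin{itemize}
\item[(V1)] $V(1)=-1$, and $V(r)\ge-1+K(r-1)^2$ for $0\le r\le 1+K^{-1/2}$;
\item[(V2)] $V(r)\le0$ for $r\ge1$, and $V(r)=0$ for $r>1+K^{-1/2}$.
\end{itemize}
For films we also assume that
\begin{itemize}
\item[(V3)] $V$ is of class $C^2$ near $1$.
\end{itemize}
We then write $\kappa=V''(1)/2\ge K$. The simplest example is the spring $-1+K(r-1)^2$, broken when it is stretched to zero energy. There are also examples of class $C^\infty$.

\medskip
\textbf{Clusters.} The energy of $X=(x_1,\dots,x_N)\in(\R^2)^N$ is
\[
E(X)=\sum_{i<j}V(|x_i-x_j|).
\]

\textbf{Films.} Let $n,h\in\mathbb N$, with $n$ large and $h\le n^2$, and let $\lambda=1+\delta$ with $|\delta|\le K^{-1/2}$. We work on the cylinder $(\R/\lambda n\Z)\times\R$. The substrate is represented by its top row $S=\{(\lambda j,0):j\in\Z/n\Z\}$. A film $X$ consists of $N=nh$ points in the closed upper half of the cylinder, and
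\[
E(X)=\sum_{i<j}V(|x_i-x_j|)+\sum_i\sum_{s\in S}V(|x_i-s|).
\]
The nominal thickness is $H=\frac{\sqrt3}{2}h$. The \emph{pseudomorphic film} $X_*$ is the image of the rows $1,\dots,h$ of $\cL$ under
\[
F=\operatorname{diag}\big(\lambda,\sqrt{(4-\lambda^2)/3}\big).
\]
Since $|F\omega_1|=\lambda$ and $|F\omega_2|=|F\omega_3|=1$, its energy is $E_*=-2N+NV(\lambda)$.

In both settings a \emph{ground state} is a minimizer of $E$ at fixed $N$. A \emph{bond} is a pair of atoms, those of $S$ included, at distance at most $1+K^{-1/2}$.

\begin{definition}
A film $X$ is \emph{coherent} if there is an injective map $X\cup S\to\cL/n\Z\omega_1$ that sends bonded atoms to nearest neighbors.
\end{definition}

\subsection{The bond graph}

\begin{lemma}\label{lem:basic}
For large $K$, ground states exist, their bond graph is connected, and their atoms are at mutual distance at least $1-\alpha$, where $\alpha:=C_0K^{-1/2}$ and $C_0\ge1$ is absolute.
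\end{lemma}

\begin{proof}
Since $V$ has finite range, a minimizing sequence can be kept bounded by translating non-interacting groups of atoms. This gives existence.

The distance bound is obtained as in \cite{Th}. The interactions of a movable atom add up to at most $0$, since it could be moved far away. Let $q$ be the largest number of atoms in a closed disc of radius $1/4$. If $q\ge2$, a movable atom in such a disc has energy at least $(q-1)K/4-Cq>0$. Hence $q=1$, and every atom interacts with at most $C$ others. Any distance $r\le 1$ therefore satisfies $K(r-1)^2\le C$.

If the graph were disconnected, we could move a component not containing $S$ far away and bring it back (vertically, for films) until its distance from the other atoms equals $1$. By (V2), this would lower the energy.
\end{proof}

From now on $X$ is a ground state and $G$ is its bond graph, drawn with straight segments. We assume $\alpha\le\eta^2$. By Lemma \ref{lem:basic} bonds do not cross, and the bounded faces of $G$ are discs. We identify an oriented bond $b$ with its vector and set $e_b=|b|-1$. We denote by $\cB$ the set of bonds not contained in $S$, and put $\|e\|^2=\sum_{b\in\cB}e_b^2$. By (V1),
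\begin{equation}\label{eq:energy}
E(X)=-\#\cB+\sum_{b\in\cB}\big(1+V(|b|)\big)\ge-\#\cB+K\|e\|^2 .
\end{equation}

\textbf{Faces.} For a bounded face $f$, let $k_f$ be the number of steps of its counterclockwise boundary walk $\partial f$. The faces with $k_f=3$ form the set $\cT$ of \emph{triangles}. The others are \emph{defects}. As in \cite{DF} we set $\mu=\sum_f(k_f-3)$. There are $\mu'\le\mu$ defects, and they have at most $4\mu$ sides in total.

The \emph{outer walk} is the boundary walk of the unbounded face. For films we take the upper unbounded face and orient the walk from left to right. Let $P$ be its number of steps. Euler's formula gives
\begin{align}
\#\cB&=3N-P-\mu-3,& \#\cT+\mu'&=2N-P-\mu-2&&\text{for clusters},\label{eq:euler1}\\
\#\cB&=3N-P-\mu+n,& \#\cT+\mu'&=2N-P-\mu+n&&\text{for films}.\label{eq:euler2}
\end{align}

\textbf{Orientations.} For $T\in\cT$ let $e_T=(\sum_{b\subset T}e_b^2)^{1/2}$, and let $\theta_T\in\R/\frac\pi3\Z$ be the direction of one of its sides. The other two sides give the same value up to $Ce_T$. On $\R/\frac\pi3\Z$ we write $|\cdot|$ for the distance from $0$.

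We write $T\sim T'$ if the two triangles share a bond. For $U\subset\cT$, $\Per(U)$ is the number of bonds that belong to exactly one triangle of $U$. Among these, $\Cut(U)$ is the number that also belong to a triangle of $\cT\setminus U$.

\section{Rigidity}\label{sec:rigidity}

In this section we separate the well-oriented triangles from the others by a short cut. We first recall the rigidity estimate of Friesecke, James and M\"uller \cite{FJM}, in its version for incompatible fields.

\begin{theorem}[\cite{MSZ}, Theorem 3.3]\label{thm:MSZ}
Let $Q\subset\R^2$ be a square, and let $A\in L^2(Q;\R^{2\times2})$ be such that its row-wise curl is a finite measure. Then there is $R\in SO(2)$ with
\[
\|A-R\|_{L^2(Q)}\le C\big(\|\dist(A,SO(2))\|_{L^2(Q)}+|\curl A|(Q)\big).
\]
By scaling, $C$ does not depend on $Q$.
\end{theorem}

\begin{pro}\label{prop:rigidity}
Let $\cF\subset\cT$ and $w=\sum_{T\in\cF}e_T^2$. There is $a:\cF\to\R/\frac\pi3\Z$ such that
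\begin{align}
\sum_{T\in\cF}|\theta_T-a_T|^2&\le Cw,\label{eq:rig1}\\
\sum_{T\in U}\ \sum_{T'\in\cF,\,T'\sim T}|a_T-a_{T'}|&\le C\sqrt{w\Per(U)}\qquad\text{for every }U\subset\cF.\label{eq:rig2}
\end{align}
\end{pro}

\begin{proof}
We first work in the plane. Let $\Omega$ be the interior of the union of the closed triangles of $\cF$. We regard $\theta_T$ and $e_T$ as piecewise constant functions $\theta$ and $e$ on $\Omega$.

\emph{Step 1: Whitney squares.} Let $\cW$ be the family of maximal half-open dyadic squares $Q$ with side $\ell_Q\ge4$ and $20Q\subset\Omega$. Their centers satisfy
\[
10\ell_Q\le\dist(x_Q,\partial\Omega)\le30\ell_Q .
\]
They cover all points of $\Omega$ at distance at least $200$ from $\partial\Omega$, and the squares $4Q$ have bounded overlap. We call two squares of $\cW$ neighbors if their distance is at most $1$. In that case their sides differ by a factor of at most $2$.

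Every atom in $20Q$ is surrounded by exactly six triangles, because their angles are $\pi/3+O(\alpha)$. Hence there is a Lipschitz map on $4Q$ that agrees on each triangle with an orientation-preserving affine map onto a unit triangle of $\cL$. On $T$, its gradient is within $Ce_T$ of a rotation by an angle congruent to $-\theta_T$. Theorem \ref{thm:MSZ} gives $\theta_Q$ with
\[
\|\theta-\theta_Q\|_{L^2(4Q)}\le C\epsilon_Q,\qquad \epsilon_Q:=\|e\|_{L^2(4Q)}.
\]
We have $\sum_Q\epsilon_Q^2\le Cw$, and for neighbors
\begin{equation}\label{eq:neighbors}
\ell_Q|\theta_Q-\theta_{Q'}|\le C(\epsilon_Q+\epsilon_{Q'}).
\end{equation}

\emph{Step 2: annuli.} Call $Q\in\cW$ \emph{annular} if $\ell_Q\ge100$ and the set $Z_Q:=\partial\Omega\cap B_{100\ell_Q}(x_Q)$ has diameter at most $\ell_Q$. Then $Z_Q$ lies within distance $31\ell_Q$ of $x_Q$. It follows that annular neighbors have the same set $Z_Q$.

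For each set $Z$ that arises in this way, fix $p\in Z$ and put $d_Z=\dist(p,\partial\Omega\setminus Z)$. If $Z_Q=Z$, then $d_Z\ge69\ell_Q$. The annulus $\{\diam Z<|x-p|<d_Z\}$ misses $\partial\Omega$ and contains $x_Q$, so it lies in $\Omega$. Join $x_Q$ to $p+\frac12d_Z\omega_1$ by a circular arc centered at $p$, followed by a radial segment. Along this path,
\[
0.9|x-p|\le\dist(x,\partial\Omega)\le|x-p|,\qquad |x-p|\ge10\ell_Q .
\]
Thus the path is covered by squares $Q'\in\cW$ such that $Q\subset CQ'$. The square $Q_Z$ containing its endpoint depends only on $Z$.

Set $a_Q=\theta_{Q_Z}$ if $Q$ is annular with $Z_Q=Z$, and $a_Q=\theta_Q$ otherwise. By \eqref{eq:neighbors}, $|a_Q-\theta_Q|\le Cg$ on $Q$, where $g=\sum_{Q'}\epsilon_{Q'}\ell_{Q'}^{-1}\chi_{CQ'}$. If $\varphi\ge0$ has Hardy--Littlewood maximal function $\varphi^*$, then
\[
\int g\varphi\le C\sum_{Q'}\epsilon_{Q'}\ell_{Q'}^{-1}\int_{Q'}\varphi^*\le C\sqrt w\,\|\varphi\|_{L^2}.
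\]
Therefore $\sum_Q\ell_Q^2|a_Q-\theta_Q|^2\le Cw$.

\emph{Step 3: definition of $a$.} We partition $\cF$ into blocks, each with a weight $\gamma$. The triangles with barycenter in a given $Q\in\cW$ form a block, on which we set $a_T=a_Q$ and $\gamma=\epsilon_Q+\ell_Q|a_Q-\theta_Q|$. Each remaining triangle is a non-annular block by itself, with $a_T=\theta_T$ and $\gamma=e_T$. Then $\sum\gamma^2\le Cw$, and \eqref{eq:rig1} follows.

Each block is adjacent to at most $C$ others, all of comparable size. The sum of $|a_T-a_{T'}|$ along the interface of two blocks is at most $C(\gamma+\gamma')$, and it vanishes if both are annular. By the Cauchy--Schwarz inequality, \eqref{eq:rig2} follows once we show that at most $C\Per(U)$ non-annular blocks contain, or are adjacent to, a triangle of $U$.

\emph{Step 4: counting.} Let $\Omega_U\subset\Omega$ be the interior of the union of the triangles of $U$. Its boundary $\Gamma$ consists of $\Per(U)$ bonds. Among the blocks to be counted, the single triangles and the squares with $\ell_Q<100$ are within distance $C$ of both $\Omega_U$ and $\partial\Omega$, and hence of $\Gamma$. There are at most $C\Per(U)$ of them. By bounded overlap, the same holds for the squares such that $4Q$ meets $\Gamma$.

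Any other square to be counted has side $\ell=2^k\ge100$ and satisfies $4Q\subset\Omega_U$. Moreover, the disc $B=B_{100\ell}(x_Q)$ contains two points of $\partial\Omega$ at distance larger than $\ell$. We claim that $\diam(\Gamma\cap B)>\ell/2$. Otherwise $\Gamma\cap B$ lies in a closed disc $B'$ of radius $\ell/2$. The connected set $B\setminus B'$ then lies in $\Omega_U$, so both points belong to $B'$, a contradiction.

Let $\cN_0$ be the set of atoms on $\Gamma$, and let $\cN_j$ be a maximal $2^j$-separated subset of $\cN_{j-1}$. Every point of $\Gamma$ is within $2^{j+1}$ of $\cN_j$. By the claim, $B_{101\ell}(x_Q)$ contains two points of $\cN_{k-3}$, and at most one of them belongs to $\cN_{k+8}$. So there are at most $C(\#\cN_{k-3}-\#\cN_{k+8})$ such squares of side $2^k$. The sum over $k$ is at most $C\#\cN_0\le C\Per(U)$.

\emph{Step 5: the cylinder.} We rescale the dyadic grid so that it is periodic, and allow only sides up to $2^{-10}\lambda n$. Squares of this largest size are declared non-annular, and $d_Z$ is replaced by $\min\{d_Z,\lambda n/4\}$. The proof is unchanged, except that in Step 4 we must count the largest squares contained in $\Omega_U$. There are at most $CN/n^2\le Cn$ of them, and if there is one then $\Per(U)\ge cn$.
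\end{proof}

We now set
\[
\cM=\{T\in\cT:|\theta_T|>\eta/8\},\qquad W=\sum_{T\in\cM}e_T^2 .
\]
No triangle of $\cM$ has a side in $S$, so $W\le2\|e\|^2$.

\begin{pro}\label{prop:cut}
There is $U\subset\cT$ with $\{|\theta_T|>\eta\}\subset U\subset\{|\theta_T|>\eta/4\}$ and
\[
\Cut(U)\le\eta\Per(U)+C_\eta W .
\]
\end{pro}

\begin{proof}
Apply Proposition \ref{prop:rigidity} to $\cM$, and let $U_t=\{T\in\cM:|a_T|>t\}$. Let $g(t)$ be the number of bonds between $U_t$ and $\cM\setminus U_t$, and let $I(t)=\int_t^\infty g$. By \eqref{eq:rig2},
\[
I(t)^2\le CW\Per(U_t).
\]
We claim that $g(t)\le\eta\Per(U_t)+C_\eta W$ for some $t\in[\eta/2,7\eta/8]$. We may assume that $g(t)>\eta\Per(U_t)$ on $[\eta/2,3\eta/4]$. Then $I^2\le-C\eta^{-1}WI'$ a.e.\ on this interval, and integration gives $I(3\eta/4)\le C\eta^{-2}W$. Hence $g(t)\le C\eta^{-3}W$ for some $t\in[3\eta/4,7\eta/8]$, which proves the claim.

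Add to $U_t$ the triangles with $|\theta_T|>\eta$, and remove those with $|\theta_T|\le\eta/4$. By \eqref{eq:rig1} this affects at most $C_\eta W$ triangles. All triangles adjacent to the resulting set $U$ lie in $\cM$, so the estimate follows.
\end{proof}

\textbf{The grain.} We fix such a set $U$ and call $\cG=\cT\setminus U$ the \emph{grain}. A bond is \emph{regular} if it belongs to a triangle of $\cG$ or to $S$. We write $P=P_0+P_1$, where $P_0$ counts the regular steps of the outer walk, and set
\[
\Lambda=\Cut(U),\qquad M=\mu+P_1+\Lambda .
\]
The integer $M$ measures the total amount of imperfection. We have
\begin{equation}\label{eq:cut}
\Per(U)\le P_1+4\mu+\Lambda\le4M,\qquad \Lambda\le4\eta M+C_\eta W .
\end{equation}

For a regular oriented bond $b$, let $\omega(b)$ be the unit vector of $\cL$ closest to $b$. For the other bonds let $\omega(b)=b$. Then $|\omega(b)-b|\le2\eta$. We extend $\omega$ additively to walks. Clearly $\omega(\partial T)=0$ for $T\in\cG$. The bounded faces outside $\cG$ have at most $4\mu+\Lambda$ regular sides in total, and so
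\begin{equation}\label{eq:burgers}
\sum_f|\omega(\partial f)|\le8\eta M .
\end{equation}

\section{Finite crystallization}\label{sec:cluster}

In this section we consider clusters. Let $B_N=\lfloor3N-\sqrt{12N-3}\rfloor$.

\begin{theorem}[Finite crystallization]\label{thm:cluster}
There is an absolute constant $K_0$ such that the following holds for every $V$ satisfying {\rm(V1)} and {\rm(V2)} with $K\ge K_0$, and for every $N\ge1$. The minimal energy is $-B_N$. The ground states are, up to rigid motions, exactly the $N$-point subsets of $\cL$ with $B_N$ bonds.
\end{theorem}

We use the corresponding result for sticky disks.

\begin{theorem}[\cite{Ha,HR}]\label{thm:HR}
Among $N$ points in the plane with mutual distances at least $1$, the largest possible number of pairs at distance $1$ is $B_N$. Every configuration attaining it is congruent to a subset of $\cL$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:cluster}]
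The optimal configurations of Theorem \ref{thm:HR} have energy $-B_N$. By \eqref{eq:energy}, a ground state satisfies
\begin{equation}\label{eq:comparison}
-\#\cB+K\|e\|^2\le-B_N .
\end{equation}
It suffices to show that $\#\cB\le B_N$. Indeed, then $\#\cB=B_N$ and all bonds have length $1$, so Theorem \ref{thm:HR} applies.

For $N$ larger than an absolute constant $N_0$, this is Proposition \ref{prop:bonds} below. Suppose that it fails for some $N\le N_0$ along a sequence $K\to\infty$. By Lemma \ref{lem:basic}, a subsequence of the ground states converges, after translations, to a configuration that contradicts Theorem \ref{thm:HR}.
\end{proof}

In the rest of this section $N$ is large. Put $\Pi=\sqrt{6\#\cT}$, which is the perimeter of a regular hexagon with the area of $\#\cT$ unit triangles. By \eqref{eq:euler1},
\begin{equation}\label{eq:pick}
12N-3=\Pi^2+6(P+\mu+\mu')+9 .
\end{equation}
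By \eqref{eq:euler1} and \eqref{eq:comparison}, $P+\mu+K\|e\|^2\le\sqrt{12N-3}$. Together these give
\begin{equation}\label{eq:budget}
P+\mu+K\|e\|^2\le\Pi+C .
\end{equation}
Since $(2\sqrt3/\pi)^{1/2}<1.051$, the Euclidean isoperimetric inequality yields
\begin{equation}\label{eq:euclid}
\Pi\le1.051\,P,\qquad \sqrt{6\#\cF}\le1.051\Per(\cF)\quad\text{for all }\cF\subset\cT .
\end{equation}

\begin{lemma}\label{lem:dominant}
After a rotation of $X$, at least half of the triangles satisfy $|\theta_T|\le\eta/4$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:rigidity} to $\cT$. By \eqref{eq:rig2} and \eqref{eq:budget}, the total variation of $a$ is at most $CK^{-1/2}\Pi$. Divide $\R/\frac\pi3\Z$ into equal arcs of length between $\eta/16$ and $\eta/8$, and let $\cF_j$ be their preimages under $a$. By averaging over the position of the arcs, we can arrange that at most $C_\eta K^{-1/2}\Pi\le\Pi/200$ bonds separate different sets $\cF_j$. Then, by \eqref{eq:budget} and \eqref{eq:euclid},
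\[
\sum_j\Per(\cF_j)\le P+4\mu+\frac{\Pi}{100}\le4\Pi-3P+C+\frac\Pi{100}\le1.16\,\Pi .
\]
Thus $\sum_j\sqrt{\#\cF_j}\le1.22\sqrt{\#\cT}$, and so $\max_j\#\cF_j\ge1.22^{-2}\#\cT\ge\frac23\#\cT$. Rotate $X$ so that the corresponding arc contains $0$. By \eqref{eq:rig1}, at most $C_\eta\|e\|^2\le\Pi\le\frac16\#\cT$ triangles have $|\theta_T-a_T|>\eta/8$.
\end{proof}

We construct the grain after this rotation, so that $\#\cG\ge\#U$.

Let $\|\cdot\|_6$ be the norm whose unit ball is the hexagon with vertices $\pm\omega_i$. It satisfies $\|v\|_6\le\frac2{\sqrt3}|v|$. A closed polygonal curve of $\|\cdot\|_6$-length $\ell$ has signed area at most $\frac{\sqrt3}{24}\ell^2$. This is the Wulff inequality, applied to the superlevel sets of the winding number. The next lemma extends it to crystals with dislocations.

\begin{lemma}\label{lem:iso}
Let $G'$ be a connected subgraph of $G$ whose bounded faces are faces of $G$. Let $\gamma$ be its outer walk, with $|\gamma|$ steps. Let $\cG'$ and $U'$ be the sets of its faces in $\cG$ and in $U$, and let $M'$ be the number of regular sides of its bounded faces outside $\cG$. Then
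\[
\Big(\sum_{b\in\gamma}\|\omega(b)\|_6\Big)^2\ge6\#\cG'+6(1-C\alpha)\#U'-C\eta M'(|\gamma|+M).
\]
\end{lemma}

\begin{proof}
Sums over $f$ refer to the bounded faces of $G'$. We have $s:=\sum_f|\omega(\partial f)|\le2\eta M'$ and $M'\le4M$.

A ray from any atom of $G'$ reaches $\gamma$ after meeting at most $C|\gamma|$ triangles, and some defects. Following the boundaries of these faces, we see that $G'$ has a spanning tree of depth $d\le C(|\gamma|+\mu)$, rooted at the starting point of $\gamma$.

For a walk $\zeta=(b_1,\dots,b_k)$ let
\[
\cA(\zeta)=\frac12\sum_{i<j}\omega(b_i)\wedge\omega(b_j).
\]
This is the signed area of the path with steps $\omega(b_i)$, closed by a chord. It is unaffected by backtracking, and
$\cA(\zeta\zeta')=\cA(\zeta)+\cA(\zeta')+\frac12\omega(\zeta)\wedge\omega(\zeta')$.

We remove the bounded faces one at a time. Let $\zeta$ be the current counterclockwise outer walk, starting at the root. As long as a bounded face remains, some bond $b$ outside the tree separates a bounded face $f$ from the unbounded one. Write $\zeta=\zeta_1b\zeta_2$ and $\partial f=b\rho$. Deleting $b$ produces the outer walk $\zeta'=\zeta_1\rho^{-1}\zeta_2$, and
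\[
\cA(\zeta)=\cA(\zeta')+\cA(\partial f)+\big(\omega(\zeta_1)-\tfrac12\omega(\zeta')\big)\wedge\omega(\partial f).
\]
Here $|\omega(\zeta')|\le s$. If we push $\zeta_1$ slightly into the unbounded face and return to the root along the tree, we obtain a Jordan curve. So this closed walk is, up to sign, a sum of distinct face boundaries, and $|\omega(\zeta_1)|\le2d+s$.

At the end only the tree is left, and its outer walk has $\cA=0$. Hence
\[
\cA(\gamma)\ge\sum_f\cA(\partial f)-Cs(d+s).
\]
For $f\in\cG$ we have $\cA(\partial f)=\sqrt3/4$. Any other face, with $k_f'$ regular sides, satisfies $\cA(\partial f)\ge|f|-C\eta k_f'k_f$, where $k_f\le3+\mu$. The triangles of $U$ have area at least $(1-C\alpha)\sqrt3/4$. Finally, the chord closing $\gamma$ has length at most $s$. The Wulff inequality now gives the assertion.
\end{proof}

\begin{pro}\label{prop:bonds}
If $N$ and $K$ exceed suitable absolute constants, then $\#\cB\le B_N$.
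\end{pro}

\begin{proof}
By \eqref{eq:budget} and \eqref{eq:cut}, $P+M\le C\Pi$. By \eqref{eq:euclid} and \eqref{eq:cut}, $\#U\le CM^2\le CM\Pi$. Lemma \ref{lem:iso} with $G'=G$ therefore gives $(P_0+1.16P_1)^2\ge\Pi^2-C\eta M\Pi$, and so
\begin{equation}\label{eq:first}
\Pi\le P_0+1.16\,P_1+C\eta M .
\end{equation}

Next consider the components of the graph of regular bonds that are not enclosed by another such component. Add to each of them the part of $G$ that it encloses. The resulting subgraphs are disjoint and contain all of $\cG$. Their outer walks are regular and have at most $\Per(\cG)$ steps in total. Summing the estimates of Lemma \ref{lem:iso}, we find $\Per(\cG)^2\ge6\#\cG-C\eta M\Pi$.

Since $\#U\le\#\cG$, this and \eqref{eq:euclid} imply
\begin{equation}\label{eq:second}
\begin{split}
\Pi&\le\sqrt{6\#\cG}+(\sqrt2-1)\sqrt{6\#U}\le\Per(\cG)+0.44\Per(U)+C\eta M\\
&\le P_0+0.44\,P_1+4\mu+2\Lambda+C\eta M .
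\end{split}
\end{equation}
In the last step we used that each side of a defect borders at most one triangle.

We add \eqref{eq:first} and \eqref{eq:second} with weights $0.76$ and $0.24$:
\[
\Pi\le P_0+0.99\,P_1+0.96\,\mu+0.48\,\Lambda+C\eta M\le P+\mu-\frac M{100}+\Lambda+C\eta M .
\]
For small $\eta$, \eqref{eq:cut} turns this into
\begin{equation}\label{eq:stability}
\Pi\le P+\mu-\frac{M}{200}+C_\eta\|e\|^2 .
\end{equation}
Comparison with \eqref{eq:budget} shows that $(K-C_\eta)\|e\|^2\le C$. So for large $K$ the last term of \eqref{eq:stability} is at most $1/400$.

If $M\ge1$ we obtain $\Pi\le P+\mu-\mu/400$. If $M=0$ the same inequality follows from \eqref{eq:first}. As $P+\mu\ge\Pi\ge2400$, \eqref{eq:pick} yields
\[
12N-3\le(P+\mu)^2-\frac{(P+\mu)\mu}{400}+6(P+\mu)+6\mu+9\le(P+\mu+3)^2 .
\]
By \eqref{eq:euler1}, this means that $\#\cB\le3N-\sqrt{12N-3}$.
\end{proof}

\section{Asymptotic analysis of films}\label{sec:film}

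In this section we consider films. Recall the critical mismatch $\delta_c$ from \eqref{eq:deltac}.

\begin{theorem}[Critical thickness]\label{thm:film}
Let $V$ satisfy {\rm(V1)--(V3)} with $K\ge K_0$, where $K_0$ is an absolute constant. For all $L\ge1$ and $\tau\in(0,1)$ there are $n_0$ and $\delta_0>0$ such that the following holds for $n\ge n_0$ and $n/L\le h\le Ln$.
\begin{itemize}
\item[(i)] If $|\delta|\le(1-\tau)\delta_c$, then $X_*$ is the only ground state, up to relabelling the atoms.
\item[(ii)] If $(1+\tau)\delta_c\le|\delta|\le\delta_0$, then no ground state is coherent.
\end{itemize}
\end{theorem}

\begin{proof}
The two assertions are Propositions \ref{prop:below} and \ref{prop:above}.
\end{proof}

\subsection{Lower bound}

We write $D=P+\mu-n$ and $\cE=E(X)+3N$. By \eqref{eq:energy} and \eqref{eq:euler2},
\begin{equation}\label{eq:excess}
\cE=D+\sum_{b\in\cB}\big(1+V(|b|)\big)\ge D+K\|e\|^2 .
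\end{equation}
Let $\Gamma$ be the cycle $\sum_{T\in\cG}\partial T$ minus the substrate circle, the latter oriented from left to right. It consists of $P_0$ bonds of the outer walk and of at most $4\mu+\Lambda$ further regular bonds, which we call \emph{inner}.

\begin{lemma}\label{lem:surface}
We have
\[
\frac M{10}\le D+\frac K4W,\qquad \frac M{10}+\frac K2\|e\|^2\le\cE,\qquad |D|\le C\cE .
\]
All but $C\cE$ steps $b$ of the outer walk are regular with $\omega(b)=\omega_1$.
\end{lemma}

\begin{proof}
By \eqref{eq:burgers}, the sum of $\omega$ along the outer walk differs from $n\omega_1$ by at most $8\eta M$. Let $P'$ be the number of regular steps with $\omega(b)\ne\omega_1$. Taking first components gives
\begin{equation}\label{eq:top}
n\le P-\tfrac12P'+9\eta M .
\end{equation}
Since $\omega(\Gamma)=-n\omega_1$, we also have $n\le P_0+4\mu+\Lambda$. Adding the two bounds with weights $4/5$ and $1/5$, we obtain
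\[
n\le P+\mu-\tfrac15M+\tfrac25\Lambda+8\eta M .
\]
The first assertion follows from \eqref{eq:cut}. The others follow from it by \eqref{eq:excess} and \eqref{eq:top}.
\end{proof}

From now on constants may depend on $V$, $L$ and $\tau$. On $T\in\cG$ let $A$ be the matrix with $Ab=\omega(b)$ for the sides $b$ of $T$. Elsewhere, and in particular below the substrate row, let $A=F^{-1}$. We set
\[
\beta=\mathrm{Id}-FA .
\]
This is the gradient of the displacement from the pseudomorphic state, in Eulerian coordinates.

\begin{lemma}\label{lem:apriori}
There are $c_1,C_1>0$ such that the following holds if $\cE+|\delta|n+1\le m\le c_1n$. The outer walk lies in $\{|x_2-H|<C_1\sqrt{nm}\}$. Moreover, $H_0:=H-C_1\sqrt{nm}\ge H/2$, and
\[
\int_{\{x_2<H_0\}}|\beta|^2\le Cm^2 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:surface}, $M+\sum_Te_T^2\le Cm$ and $\Per(\cG)\le Cn$. Apply Proposition \ref{prop:rigidity} to $\cG$. The total variation of $a$ is at most $C\sqrt{nm}$.

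Take the first component of the identity $\sum_{T\in\cG}|a_T|\,\omega(\partial T)=0$ and use Lemma \ref{lem:surface}. We find that the sum of $|a_T|$ along the outer walk exceeds the sum along the substrate by at most $C\sqrt{nm}$. By \eqref{eq:rig1} and the Cauchy--Schwarz inequality, the same holds for $|\theta_T|$. On the substrate $|\theta_T|\le Ce_T$. Hence the height varies by at most $C\sqrt{nm}$ along the outer walk.

By \eqref{eq:euler2}, $\#\cT=2N+O(m)$. So the bounded faces have total area $\frac{\sqrt3}2N+O(n\sqrt m+m^2)$. Dividing by $\lambda n$ locates the outer walk.

Below $H_0$, $\curl A$ is carried by the inner bonds and has mass at most $Cm$ per period. Also, $\dist(A,SO(2))$ is at most $Ce_T$ on $T\in\cG$, and at most $C|\delta|$ elsewhere. Apply Theorem \ref{thm:MSZ}, in the universal cover, to a square of side $2(H+\lambda n)$ whose top is at height $H_0$. This gives $\|A-R\|_{L^2}\le Cm$. Since $A=F^{-1}$ on the lower half of the square, we may replace $R$ by $F^{-1}$.
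\end{proof}

In the next two lemmas we assume that
\begin{equation}\label{eq:range}
|\delta|\le C_2\frac{\log n}{n}
\end{equation}
for a fixed $C_2$. The symbol $o(1)$ refers to $n\to\infty$, uniformly in $h$, $\delta$ and $X$. Since $\cE\le E_*+3N\le C\log^2n$, Lemma \ref{lem:apriori} applies with $m=\log^3n$, and there are at most $m$ inner bonds.

Let $\sigma=\tau/10$. Choose $H_1\in[H-2n^{1-\sigma},H-n^{1-\sigma}]$ such that no inner bond is within distance $n^{1-2\sigma}$ of the height $H_1$, and put
\[
I=\int_{\{x_2<H_1\}}\beta_{11} .
\]
Let $\cG_1$ be the set of triangles of $\cG$ that meet $\{x_2<H_1\}$ and on which $|\beta|\le1/\log n$. We define $\xi=(\xi_1,\xi_2,\xi_3)$ on $T\in\cG_1$ by $\xi_i=|b_i|-|F\omega_i|$, where $b_i$ is the side with $\omega(b_i)=\omega_i$. Elsewhere we set $\xi=0$.

Since $b_i=(\mathrm{Id}-\beta)^{-1}F\omega_i$, we have $\xi_i=\omega_i\cdot\beta\omega_i+O(|\beta|^2+|\delta||\beta|)$ on $\cG_1$. Lemma \ref{lem:apriori} gives
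\begin{equation}\label{eq:linearization}
\|\xi\|_{L^2}\le Cm,\qquad\int_{\{x_2<H_1\}}|\xi_i-\omega_i\cdot\beta\omega_i|\le Cm^3 .
\end{equation}

\begin{lemma}\label{lem:expansion}
Under \eqref{eq:range},
\[
E(X)-E_*\ge D+\frac K2W+\frac{2\kappa}{\sqrt3}\Big((1-o(1))\int|\xi|^2-(2+o(1))|\delta||I|\Big)-o(1).
\]
\end{lemma}

\begin{proof}
The bonds of the triangles of $\cM$ contribute at least $\frac K2W$ to \eqref{eq:excess}, and none of them belongs to a triangle of $\cG_1$. For $T\in\cG_1$, Taylor's formula gives
\[
\frac12\sum_{b\subset T}\big(1+V(|b|)\big)\ge\frac12\Big(1+V(\lambda)+V'(\lambda)\xi_1+(\kappa-o(1))|\xi|^2\Big),
\]
where $V'(\lambda)=(2\kappa+o(1))\delta$. We sum over $\cG_1$. The substrate bonds included in this sum contribute $O(n\delta^2)=o(1)$.

By Lemma \ref{lem:apriori} and $\#U\le CM^2$, we have $\#\cG_1\ge2N-Cn^{2-\sigma}$. So the constant terms add up to at least $E_*+3N-o(1)$. Since $|T|=\frac{\sqrt3}4(1+O(|\beta|+|\delta|))$, we may replace $\frac12\sum_T$ by $\frac2{\sqrt3}\int$ in the other terms, within the stated errors. Finally, $\int\xi_1=I+O(m^3+m\sqrt n)$ by \eqref{eq:linearization}, where the last term accounts for the triangles that cross the height $H_1$.
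\end{proof}

The integral $I$ can be large only if there are dislocations. We now bound their cost from below.

\begin{lemma}\label{lem:self}
Under \eqref{eq:range},
\[
\int|\xi|^2\ge(1-9\sigma)\frac{\log n}{4\pi H}\,|I|-o(1).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Burgers vectors.} The inner bonds below $H_1$ form a cycle. Decompose it into closed walks $\gamma_j$, with at most $m$ steps in total. These walks are contractible. Let $y_j\in\gamma_j$ and $\bb_j=\omega(\gamma_j)\in\cL$. Then $\sum_j|\bb_j|\le m$.

Let $v$ be a Lipschitz vector field that vanishes above $H_1$, and let $\nabla^\perp v$ be the matrix with rows $(-\partial_2v_i,\partial_1v_i)$. On the sides of the triangles of $\cG$ we have $\beta b=b-F\omega(b)$, and $b-F\omega(b)=0$ on the substrate. Stokes' theorem therefore gives
\begin{equation}\label{eq:stokes}
\int\beta:\nabla^\perp v=-\sum_jv(y_j)\cdot F\bb_j+O(m^2\|\nabla v\|_\infty).
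\end{equation}

Let $s_k=n^\sigma\exp(k\sqrt{\log n})$ for $0\le k\le J:=\lfloor(1-4\sigma)\sqrt{\log n}\rfloor$. Join two indices $i,j$ if $|y_i-y_j|\le s_k$, and call the connected components \emph{groups of level $k$}. They have diameter at most $ms_k$. For $k<J$, each group is contained in a \emph{parent} of level $k+1$.

Write $\bb(Y)=\sum_{j\in Y}\bb_j$, and let $\Theta$ be the sum of $|\bb(Y)|$ over the groups of level $J$. Taking $v=(H_1-x_2)_+\omega_1$ in \eqref{eq:stokes}, we obtain
\begin{equation}\label{eq:I}
|I|\le\lambda H\Theta+Cm^2n^{1-3\sigma}.
\end{equation}
We may thus assume that $\Theta>0$.

\emph{Step 2: dominant groups.} Give each group of level $J$ the weight $\varpi(Y)=|\bb(Y)|$. Going down the levels, divide the weight of each parent among its children in proportion to $|\bb(\cdot)|$. We consider only groups of positive weight, and let $p(Y)$ be the fraction received by $Y$. By the triangle inequality, $\varpi(Y)\le|\bb(Y)|$.

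On each level, $\varpi/\Theta$ is a probability distribution with entropy in $[0,\log m]$. The entropy of level $k$ exceeds that of level $k+1$ by $-\Theta^{-1}\sum\varpi(Y)\log p(Y)$, the sum being over level $k$. Call a group of level $k<J$ \emph{dominant} if $p(Y)\ge1-\sigma$. For the other groups $-\log p(Y)\ge\sigma$. Summing over all levels, we get
\begin{equation}\label{eq:entropy}
\sum_{Y\text{ dominant}}\varpi(Y)\ge\Theta\Big(J-\frac{\log m}\sigma\Big)=(1-o(1))\Theta J .
\end{equation}

\emph{Step 3: the energy around a dominant group.} Let $Y$ be dominant of level $k$, and let $\bb=\bb(Y)$. Use polar coordinates $(r,\vartheta)$ centered at one of its points $y$, with $\vartheta$ measured from $\bb$. Set
\[
r_1=m^4s_k,\qquad r_2=s_{k+1}/2,\qquad \ell=\log(r_2/r_1)=(1-o(1))\sqrt{\log n}.
\]
Let $\chi$ be smooth, equal to $\ell-1$ on $(-\infty,\log r_1]$ and to $0$ on $[\log r_2,\infty)$, with $-1\le\chi'\le0$ and $|\chi''|\le C$. We also require $\chi'=-1$ on $[\log r_1+1,\log r_2-1]$. Define
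\[
\Psi=\chi(\log r)\,r\sin\vartheta,\qquad v=(-\partial_2\Psi,\partial_1\Psi).
\]
Then $|v|\le\ell$ and $|\nabla v|\le C/r_1$. Moreover, $v=-(\ell-1)\bb/|\bb|$ at the points of $Y$, and $v=0$ at the points outside its parent. On each other child of this parent, $v$ oscillates by at most $Cm^{-3}$. The values $|\bb(\cdot)|$ of these children add up to at most $\sigma|\bb|/(1-\sigma)$. Since $|\bb|\ge1$, \eqref{eq:stokes} gives
\begin{equation}\label{eq:pairing}
\int\beta:\nabla^\perp v\ge(1-2\sigma)\ell|\bb| .
\end{equation}

The matrix $\Sigma=\nabla^\perp v$ is the cofactor matrix of $\nabla^2\Psi$. It is symmetric, so we can write $\Sigma=\sum_it_i\,\omega_i\otimes\omega_i$, where
$|t|^2=\frac43|\Sigma|^2-\frac13(\operatorname{tr}\Sigma)^2$.
In the annulus where $\chi'=-1$ one computes $|\Sigma|^2=2/r^2$ and $(\operatorname{tr}\Sigma)^2=4\sin^2\vartheta/r^2$. Hence $\int|t|^2\le4\pi\ell+C$.

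By \eqref{eq:linearization} and $r_1\ge n^\sigma$, the left-hand side of \eqref{eq:pairing} equals $\int t\cdot\xi+o(1)$. The discs $B_{s_k}(y_j)$ contribute at most $Cr_1^{-1}\sqrt m\,s_k\|\xi\|_{L^2}=o(1)$ to this integral. On $O_Y:=B_{r_2}(y)\setminus\bigcup_jB_{s_k}(y_j)$, the Cauchy--Schwarz inequality thus yields
\[
\int_{O_Y}|\xi|^2\ge(1-4\sigma)\frac{\ell}{4\pi}|\bb|^2\ge(1-4\sigma)\frac\ell{4\pi}\varpi(Y).
\]

The sets $O_Y$ of one level are disjoint, since each parent has at most one dominant child. Those of different levels are disjoint by construction. By \eqref{eq:entropy} we obtain $\int|\xi|^2\ge(1-8\sigma)\Theta\log n/(4\pi)$, and \eqref{eq:I} concludes the proof.
\end{proof}

\begin{pro}\label{prop:below}
Assertion {\rm(i)} of Theorem \ref{thm:film} holds.
\end{pro}

\begin{proof}
We have $E(X)\le E_*$ and $2|\delta|\le(1-10\sigma+o(1))\log n/(4\pi H)$. Lemmas \ref{lem:expansion} and \ref{lem:self} give $D+\frac K2W\le o(1)$. Since $D$ and $M$ are integers, Lemma \ref{lem:surface} shows that $M=0$ and $D\le0$.

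Thus all bounded faces lie in $\cG$, and $P\le n$. The sum of $\omega$ along the outer walk is $n\omega_1$, so this walk has exactly $n$ steps, all with $\omega(b)=\omega_1$.

Integrating $\omega$ gives a map $X\cup S\to\cL/n\Z\omega_1$. It sends triangles to lattice triangles, preserving orientation. It sends the substrate once around row $0$, and the outer walk once around some other row. By degree theory, it covers each triangle between these rows exactly once, and no other triangle. Since $\#\cT=2nh$ by \eqref{eq:euler2}, the other row is row $h$. Counting atoms and bonds, we see that $G$ is isomorphic to the lattice graph on the rows $0,\dots,h$.

Write the inverse map as $x\mapsto Fx+u(x)$, with $u$ periodic and piecewise affine. Then $u=0$ on row $0$, and $|\nabla u|\le C\eta$. Here and in the rest of this proof $c$ and $C$ are absolute, while $C_V$ depends on $V$. By (V1) and (V3), if $\rho$ is close enough to $1$, then
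\[
V(r)\ge V(\rho)+V'(\rho)(r-\rho)+\tfrac K2(r-\rho)^2\qquad\text{for }0\le r\le1+K^{-1/2}.
\]
We use this with $\rho=|F\omega_i|$ and $r=|(F+\nabla u)\omega_i|$, so that $r-\rho=\omega_i\cdot\nabla u\,\omega_i+O(\eta|\nabla u|)$. The linear term is present only for $i=1$. In that case $r-\rho=\partial_1u_1+O(|\nabla u|^2)$, and $\partial_1u_1$ sums to zero along each row. Hence
\[
0\ge E(X)-E_*\ge cK\int|\operatorname{sym}\nabla u|^2-(CK\eta^2+C_V|\delta|)\int|\nabla u|^2 .
\]

Korn's inequality $\int|\nabla u|^2\le C\int|\operatorname{sym}\nabla u|^2$ holds here with an absolute constant. To see this, extend $u$ by zero downwards, extend it across the top by Nitsche's reflection \cite{Ni}, and integrate by parts on the cylinder. Since $\eta$ is small and $\delta\to0$, we conclude that $u=0$.
\end{proof}

\subsection{Upper bound}

We now construct films with dislocations.

\begin{lemma}\label{lem:upper}
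Let $n$ be large and $\delta_0$ small.
\begin{itemize}
\item[(a)] If $1/n\le|\delta|\le\delta_0$, then $\min E+3N\le Cn|\delta|\,|\log|\delta||$.
\item[(b)] If $|\delta|\ge(1+\tau)\delta_c$ and \eqref{eq:range} holds, then $\min E\le E_*-c\log n$.
\end{itemize}
\end{lemma}

\begin{proof}
The classical displacement field of an edge dislocation is, in polar coordinates,
\[
u^d=\frac1{2\pi}\Big(\vartheta+\tfrac13\sin2\vartheta,\ -\tfrac13\log r-\tfrac13\cos2\vartheta\Big)\in\R^2/\Z\omega_1 .
\]
A direct computation gives
\begin{equation}\label{eq:volterra}
\sum_i(\omega_i\cdot\nabla u^d\omega_i)^2=\frac{1+\cos^2\vartheta}{12\pi^2r^2},
\end{equation}
whose integral in $\vartheta$ is $1/(4\pi r^2)$.

Let $z=\tau/(10L)$. Fix a smooth map $\Phi:((\R/\Z)\times\R)\setminus\{(0,z)\}\to\R^2/\Z\omega_1$ which equals $0$ for $x_2\le z/4$, equals $x_1\omega_1$ for $x_2\ge2z$, and equals $-u^d(\cdot-(0,z))$ near $(0,z)$. Such a map exists because the degrees match. For $q\in\mathbb N$ and a diagonal matrix $A_0$ with first entry $1/\lambda$, put
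\[
p=\lambda n/q,\qquad \phi(x)=A_0x+\operatorname{sign}(\delta)\,\Phi(x/p).
\]
This map has $q$ singular points on the cylinder, and we denote by $r$ the distance from them. Fix a large constant $r_0$. As atoms we take the $N$ lowest points of $\phi^{-1}(\cL)\cap\{x_2>0,\ r>r_0\}$, choosing those of the last row consecutively.

In both cases below, $\nabla\phi$ is close to $\mathrm{Id}$ for $r>r_0/2$. So two atoms are bonded exactly when they correspond locally to nearest neighbors of $\cL$. The rows above the height $2zp$ are horizontal, and the complete ones have $n+\operatorname{sign}(\delta)q$ atoms. Counting neighbors, we find $\#\cB\ge3N-Cq$.

(a) Take $q=\lfloor|\delta|n\rfloor$ and $A_0=\operatorname{diag}(1/\lambda,1)$. Then $|\nabla\phi-\mathrm{Id}|$ is at most $C/r$ below the height $2zp$, and at most $C/n$ above it. Hence $E+3N\le Cq\log p$.

(b) Take $q=1$ and $A_0=F^{-1}$, and let $\tilde\beta=\mathrm{Id}-F\nabla\phi$. The film has height $(1+o(1))H$ and has $N-O(1)$ bonds of type $\omega_1$. A bond of type $\omega_i$ has length
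\[
|F\omega_i|+\omega_i\cdot\tilde\beta\omega_i+O(r^{-2}+|\delta|r^{-1}).
\]
Expanding $V$ and replacing sums by integrals over the film, we get
\[
E-E_*\le\frac{2\kappa}{\sqrt3}\int\Big(2\delta\tilde\beta_{11}+\sum_i(\omega_i\cdot\tilde\beta\omega_i)^2\Big)+o(\log n).
\]
The integral of $\tilde\beta_{11}$ over a horizontal circle is $0$ below the singular point, and $-\lambda\operatorname{sign}(\delta)$ above it. That point has height $zp\le\tau H/8$. By \eqref{eq:volterra},
\[
E-E_*\le\frac{2\kappa}{\sqrt3}\Big(\frac{\log n}{4\pi}-2|\delta|H\big(1-\tfrac\tau8\big)\Big)+o(\log n)\le-c\log n .\qedhere
\]
\end{proof}

\begin{pro}\label{prop:above}
Assertion {\rm(ii)} of Theorem \ref{thm:film} holds.
\end{pro}

\begin{proof}
By Lemma \ref{lem:upper}(a), Lemma \ref{lem:apriori} applies with $m=Cn|\delta||\log|\delta||$ if $\delta_0$ is small. Call a height in $(0,H_0)$ \emph{good} if the horizontal circle at that height meets no atom and no inner bond. The other heights have measure at most $Cm$. A good circle lies in the grain. Otherwise it would lie entirely outside, and every vertical segment from it to the substrate would meet one of the at most $Cm$ inner bonds.

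Suppose that $X$ is coherent. Consecutive triangles along a good circle share a bond. By injectivity, the increments of the labelling on all these triangles agree with $\omega$ up to one fixed symmetry of $\cL$. Therefore $\oint A\omega_1\,dx_1$ is a unit vector of $\cL$ multiplied by an element of $n\Z$. Since $A$ is close to $\mathrm{Id}$, it equals $n\omega_1$. Thus, at every good height,
\begin{equation}\label{eq:closed}
\oint(A_{11}-1)\,dx_1=-\delta n,\qquad\oint\beta_{11}\,dx_1=0 .
\end{equation}

On $T\in\cG$ the matrix $A$ is within $Ce_T$ of a rotation, so $|A_{11}-1|\le C(e_T+|\beta|^2+\delta^2)$. Integrating the first identity over the good heights gives
\[
|\delta|n^2\le C(n\sqrt m+m^2).
\]
For small $\delta_0$ the term $m^2$ can be absorbed. We obtain $|\delta|n\le C|\log|\delta||\le C\log n$, so \eqref{eq:range} holds.

We may therefore repeat the argument with $m=\log^3n$. The second identity in \eqref{eq:closed} and Lemma \ref{lem:apriori} then give $|I|\le Cm\sqrt{nm}$. By Lemmas \ref{lem:surface} and \ref{lem:expansion}, $E(X)\ge E_*-o(1)$. This contradicts Lemma \ref{lem:upper}(b).
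\end{proof}

The proof shows that in case (ii) the identities \eqref{eq:closed} fail at some good height. Hence every ground state contains a ring of triangles which, together with the substrate, forms a Burgers circuit that does not close.

\end{document}
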